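\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[The isospectral Hilbert scheme and commuting matrices]
{The isospectral Hilbert scheme, commuting matrices, and the $n!$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\SL}{SL}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\sHom}{{\mathcal H}om}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\begin{document}

\begin{abstract}
We give a short proof of Haiman's theorem that the isospectral Hilbert
scheme of $n$ points in the plane is normal, Cohen-Macaulay and
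Gorenstein, with canonical sheaf $\Ocal(-1)$. It uses Fogarty's
theorem, textbook commutative algebra, and linear algebra.

The main step is to choose a Hermitian metric on the functions on a free
$S_n$-orbit in $(\CC^2)^n$ so that the multiplication operators have a
nondegenerate limit when the points collide. The matrix identities
involved come from Griffeth's recent proof of the $n!$ theorem. Applying
them to orbits removes the need for the Cherednik algebra and its
representation theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $H_n$ be the Hilbert scheme of subschemes of length $n$ in $\CC^2$.
Such a subscheme has $n$ points, counted with multiplicity. A subscheme
together with an ordering of these points is a point of the
\emph{isospectral Hilbert scheme} $X_n$. The main theorem of Haiman's
paper \cite{Hai01} says that $X_n$ is normal, Cohen-Macaulay and
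Gorenstein, with canonical sheaf $\Ocal(-1)$. We reprove it here in full,
as Theorem~\ref{t:main} in \S\ref{ss:main}. Among its consequences are
the $n!$ conjecture of Garsia and Haiman \cite{GH93} and Macdonald's
positivity conjecture.

Haiman's proof is an induction through nested Hilbert schemes. It rests
on a difficult freeness theorem for the subspace arrangements called
polygraphs. Turner \cite{Tur26} has announced a direct proof of a related
freeness statement. Bezrukavnikov and Kaledin \cite{BK04} constructed
the associated vector bundle of rank $n!$ by quantization in positive
characteristic. The Gorenstein property of the \emph{normalization} of
$X_n$ was proved by Ginzburg \cite{Gin12}, using Hodge modules, and by
Losev \cite{Los19}. Ellingsrud and Str{\o}mme \cite{ES} proposed a short
argument for the $n!$ theorem, which we have not been able to
complete.\footnote{The proof of Lemma 7.2 there divides by a function
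that vanishes identically on some components of the scheme in question.}

The simplest proof of the $n!$ theorem known to us, and the closest to
this paper, is due to Griffeth \cite{Gri26}. He starts with an
irreducible module $L(\lambda)$ for the rational Cherednik algebra and
gives it its Kempf--Ness metric. A trace computation shows that certain
combinations of the generators and their adjoints commute. A positivity
argument shows that these combinations make $L(\lambda)$ a cyclic module
with one-dimensional socle. He then has to identify this module. For
that he constructs a second grading, using the classification of the
$L(\lambda)$ and the uniqueness of the metric, and compares it with a
filtration. Finally he applies an earlier theorem of his, which relates
the associated graded module to the Garsia--Haiman module.

Our observation is that one can work with commuting operators from the
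start. We take the coordinates, acting by multiplication on the
functions on a free $S_n$-orbit in $(\CC^2)^n$. We choose a metric by
minimization and let the $n$ points converge in $H_n$ to a subscheme
supported at the origin. The matrices stay bounded, the positivity
argument applies to their limit, and the limit is identified by
continuity. This dispenses with the Cherednik algebra, its modules, the
uniqueness of the metric, the gradings, the filtration and the
identification theorem. The proof of Theorem~\ref{t:main} involves no
partitions, no Specht modules and no induction on $n$.

Several ingredients are borrowed. The use of a metric, the relations
$F_{ij}=K_{ij}$ of \S\ref{ss:ineq}, and the positivity argument of
\S\ref{ss:nilp} are Griffeth's \cite[Lemmas 2.6 and 3.1]{Gri26}. Our
trace inequality is the commutative counterpart of the computation in
\cite[Theorem 2.4]{Gri26}. It is also a matrix analogue of Verbitsky's
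theorem on hyperholomorphic bundles \cite{Ver96}. The equation we solve
is a moment map equation of the kind studied by Kronheimer \cite{Kro89}
and Sardo Infirri \cite{SI96}. Its solvability is a case of King's
version \cite{Kin94} of the Kempf--Ness theorem; we prove it by
minimizing the norm of the moment map, as in \cite{Nes84}. The preprint
\cite{NAH}, of which we have seen only a part, treats metrics of this
sort for quaternionic reflection groups. We do not use it, and we claim
no priority over it for Propositions \ref{p:ineq} and \ref{p:exist}.
Degeneration of orbits goes back to \cite{GH93}. The coordinate charts
and the bilinear form in Section~\ref{s:hilb} are Haiman's
\cite[\S\S3.6--3.7]{Hai01}. Everything we need from these sources is
proved below.

In Section~\ref{s:hilb} we reduce Theorem~\ref{t:main} to a statement
about the rank of a bilinear form, Theorem~\ref{t:rank}.
Section~\ref{s:const} proves that statement. Section~\ref{s:appl}
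derives the $n!$ theorem and comments on the scope of the method.

\section{The isospectral Hilbert scheme}\label{s:hilb}

\subsection{Preliminaries}\label{ss:prelim}

All schemes are of finite type over $\CC$, and points are closed points.
Put $[n]=\{1,\dots,n\}$ and
\[
R=\CC[x,y],\qquad S=R^{\otimes n}=\CC[x_1,y_1,\dots,x_n,y_n].
\]
The group $S_n$ permutes the factors of $(\CC^2)^n=\Spec S$, with
$wx_i=x_{w(i)}$ and $wy_i=y_{w(i)}$. We write $\epsilon$ for the sign
character and $s_{ij}$ for the transposition of $i$ and $j$.

The points of $H_n$ are the ideals $I\subseteq R$ with $\dim R/I=n$. The
algebras $R/I$ are the fibers of the \emph{tautological bundle} $B$, a
quotient of $\Ocal_{H_n}\otimes R$. The \emph{Chow morphism}
$\sigma\colon H_n\to(\CC^2)^n/S_n$ sends $I$ to the points of $V(I)$ with
their multiplicities. The \emph{generic locus} $H_n^\circ$ is the open
set where these $n$ points are distinct.

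\begin{defn}
The scheme $X_n\subseteq H_n\times(\CC^2)^n$ is the fiber product of
$H_n$ and $(\CC^2)^n$ over $(\CC^2)^n/S_n$, with its reduced structure.
Its projection to $H_n$ is denoted by $\rho$. We write $\Ocal(1)$ both
for $\wedge^nB$ and for $\rho^*\wedge^nB$.
\end{defn}

By \cite[Proposition 2.12]{Hai98}, this $\Ocal(1)$ is the twisting sheaf
that goes by the same name in \cite{Hai01}. We shall use the following
standard facts.
\begin{itemize}
\item[(A)] $H_n$ is nonsingular and irreducible of dimension $2n$. The
morphism $\sigma$ is proper, and is an open embedding on $H_n^\circ$
\cite{Fog68}.
\item[(B)] If $\rho\colon X\to H$ is finite and flat and $H$ is a
nonsingular variety, then $X$ is Cohen-Macaulay and
$\rho_*\omega_X\cong\sHom(\rho_*\Ocal_X,\omega_H)$ as
$\rho_*\Ocal_X$-modules. If $\omega_X$ is invertible, then $X$ is
Gorenstein \cite{BH93,Har66}.
\item[(C)] A Cohen-Macaulay scheme whose singular locus has codimension
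at least two is normal (Serre's criterion, see \cite{BH93}).
\end{itemize}

\subsection{The curvilinear locus}\label{ss:curv}

For a nonzero linear form $z\in R$, let $U_z\subseteq H_n$ be the open
set on which $1,z,\dots,z^{n-1}$ is a basis of $R/I$. Let
$U=\bigcup_zU_z$.

\begin{lem}\label{l:codim}
The complement $W=H_n\setminus U$ has codimension at least two.
\end{lem}

\begin{proof}
If $V(I)$ has at least $n-1$ distinct points, it consists of reduced
points and at most one double point. A general linear form $z$ then
embeds it in the line, so $I\in U_z$. Thus $V(I)$ has at most $n-2$
distinct points when $I\in W$.

The pairs consisting of an ideal $I\in W$ and a basis of $R/I$ form a
scheme of dimension $\dim W+n^2$. Such a pair is determined by the
commuting matrices $a,b$ of multiplication by $x,y$, together with the
coordinate vector $v$ of $1$. The matrix $a$ has at most $n-2$ distinct
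eigenvalues. Fix one of the finitely many possible patterns of Jordan
blocks, leaving the eigenvalues free, and let $d$ be the dimension of a
conjugacy class with this pattern. Then $a$ depends on at most $d+n-2$
parameters, $b$ lies in its centralizer, of dimension $n^2-d$, and $v$
depends on $n$ parameters. Hence $\dim W+n^2\le n^2+2n-2$.
\end{proof}

\begin{lem}\label{l:charts}
The open set $\rho^{-1}(U)\subseteq X_n$ is nonsingular, and
$\omega_{H_n}\cong\Ocal_{H_n}$.
\end{lem}

\begin{proof}
The set $U_x$ is an affine space with coordinates
$e_1,\dots,e_n,a_0,\dots,a_{n-1}$. Its points are the ideals
\[
\bigl(x^n-e_1x^{n-1}+\dots+(-1)^ne_n,\ y-a(x)\bigr),\qquad
a(x)=a_0+\dots+a_{n-1}x^{n-1}.
\]
Inside $U_x\times(\CC^2)^n$, the set $\rho^{-1}(U_x)$ is defined by the
conditions that $e_k$ be the $k$-th elementary symmetric function of the
$x_i$ and that $y_i=a(x_i)$. With its reduced structure it is therefore
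an affine space with coordinates $x_1,\dots,x_n,a_0,\dots,a_{n-1}$.

The form $\nu=dx_1\wedge dy_1\wedge\dots\wedge dx_n\wedge dy_n$ is
$S_n$-invariant, so it descends to $H_n^\circ$. The Jacobians
$\det(\partial e_k/\partial x_i)$ and $\det(\partial y_i/\partial a_k)$
are both $\pm\prod_{i<j}(x_i-x_j)$. Hence
\[
\nu=\pm\,de_1\wedge\dots\wedge de_n\wedge da_0\wedge\dots\wedge da_{n-1},
\]
which has no zero or pole on $U_x$.

The group $\SL_2(\CC)$ acts on $X_n$ and $H_n$, fixes $\nu$, and permutes
the $U_z$ transitively. So $\rho^{-1}(U)$ is nonsingular and $\nu$ has no
zero or pole on $U$. By (A) and Lemma~\ref{l:codim}, $\nu$ trivializes
$\omega_{H_n}$.
\end{proof}

\subsection{A bilinear form}\label{ss:form}

For $I\in H_n$, define a surjective linear map
\[
\tau_I\colon S\to\wedge^n(R/I),\qquad
f_1\otimes\dots\otimes f_n\mapsto f_1\wedge\dots\wedge f_n .
\]
After choosing a basis of the target, we regard $\tau_I$ as a linear
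functional. It gives a symmetric bilinear form on $S$,
\[
\beta_I(f,g)=\tau_I(fg).
\]
This form factors through $(R/I)^{\otimes n}$, and its rank depends only
on the isomorphism class of the algebra $R/I$.

For $I\in H_n^\circ$, the orderings of the points of $V(I)$ make up a
free $S_n$-orbit $\Omega_I\subseteq(\CC^2)^n$. The ring $\CC[\Omega_I]$
of functions on it is a quotient of $S$, and is a copy of the regular
representation.

\begin{lem}\label{l:generic}
Let $I\in H_n^\circ$.
\begin{itemize}
\item[(1)] The kernel of $\beta_I$ is the ideal of $\Omega_I$. In
particular, $\beta_I$ has rank $n!$.
\item[(2)] If a linear functional $\ell$ on $S$ factors through
$\CC[\Omega_I]$ and satisfies $\ell(wf)=\epsilon(w)\ell(f)$ for all $w$
and $f$, then $\ell$ is a multiple of $\tau_I$.
\end{itemize}
\end{lem}

\begin{proof}
Let $p=(p_1,\dots,p_n)\in\Omega_I$, and identify $R/I$ with $\CC^n$ by
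evaluation at the $p_j$. Then
$\tau_I(f_1\otimes\dots\otimes f_n)=\det(f_i(p_j))$, that is,
$\tau_I(f)=\sum_w\epsilon(w)f(wp)$. So $\beta_I$ factors through
$\CC[\Omega_I]$, where it is diagonal with entries $\pm1$ in the basis of
delta functions. This gives (1). Part (2) holds because $\epsilon$ occurs
just once in the regular representation.
\end{proof}

The substance of the main theorem is that the rank does not drop when
the points collide. We prove the following in Section~\ref{s:const},
which does not depend on \S\ref{ss:main}.

\begin{thm}\label{t:rank}
If $I\in H_n$ and $V(I)$ is supported at the origin, then $\beta_I$ has
rank $n!$.
\end{thm}

\subsection{Main theorem}\label{ss:main}

\begin{thm}[Haiman]\label{t:main}
The scheme $X_n$ is normal, Cohen-Macaulay and Gorenstein, and
$\omega_{X_n}\cong\Ocal(-1)$. The morphism $\rho$ is finite and flat of
degree $n!$, and its fiber over $I$ is $\Spec(S/\ker\beta_I)$.
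\end{thm}

\begin{proof}
The forms $\beta_I$ come from the symmetric pairing of vector bundles
\[
\beta\colon B^{\otimes n}\otimes B^{\otimes n}\to B^{\otimes n}\to
\wedge^nB=\Ocal(1),
\]
in which the first arrow is multiplication. Its rank is $n!$ on the dense
open set $H_n^\circ$, and so at most $n!$ everywhere. The set where the
rank is less than $n!$ is closed and stable under dilations of $\CC^2$.
Since $\sigma$ is proper, the dilates $t\cdot V(I)$ of any subscheme have
a limit in $H_n$ as $t\to0$, and this limit is supported at the origin.
By Theorem~\ref{t:rank}, the set is empty.

Thus $\beta$ has constant rank on the variety $H_n$, and its kernel is a
subbundle of $B^{\otimes n}$. The kernel is also an ideal. The quotient
$P$ is a bundle of algebras of rank $n!$ with fibers $S/\ker\beta_I$, on
which $\beta$ is a perfect pairing. As $\beta(fg,h)=\beta(f,gh)$, we get
an isomorphism of $P$-modules
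\begin{equation}\label{e:dual}
P\cong\sHom(P,\Ocal(1)).
\end{equation}

Let $Y=\Spec P$, a closed subscheme of $H_n\times(\CC^2)^n$ which is
finite and flat over $H_n$. We claim that $Y=X_n$. By
Lemma~\ref{l:generic}(1), the fiber of $Y$ over $I\in H_n^\circ$ is the
reduced orbit $\Omega_I$. So the part of $Y$ over $H_n^\circ$ is \'etale
over $H_n^\circ$, hence reduced, and equals $\rho^{-1}(H_n^\circ)$. Since
$P$ is locally free, a local section of $P$ that vanishes over
$H_n^\circ$ is zero. Hence $Y$ is reduced and is the closure of
$\rho^{-1}(H_n^\circ)$. In particular, $Y$ is an $S_n$-stable closed
subscheme of $X_n$. It meets every fiber of $\rho$, and $S_n$ is
transitive on the points of each fiber. This proves the claim.

By (B), $X_n$ is Cohen-Macaulay. By (B), Lemma~\ref{l:charts} and
\eqref{e:dual},
\[
\rho_*\omega_{X_n}\cong\sHom(P,\Ocal_{H_n})\cong P\otimes\Ocal(-1)
\]
as $P$-modules. So $\omega_{X_n}\cong\Ocal(-1)$, and $X_n$ is Gorenstein.
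Finally, $\rho$ is finite and flat, so Lemmas \ref{l:codim} and
\ref{l:charts} show that the singular locus of $X_n$ has codimension at
least two. By (C), $X_n$ is normal.
\end{proof}

\section{Balanced constellations}\label{s:const}

\subsection{First definitions}\label{ss:defs}

Let $M=\CC S_n$ be the left regular representation, with the Hermitian
inner product in which the group elements are orthonormal. Inner products
are linear in the first argument. Fix unit vectors $v_+$ and $v_-$
spanning the trivial and sign subrepresentations. For operators on $M$ we
put $\ip ab=\tr(ab^*)$ and $\|a\|^2=\ip aa$. As operators, the elements
of $S_n$ are unitary and mutually orthogonal, with $\|w\|^2=n!$.
Transpositions are self-adjoint and have trace zero.

\begin{defn}
A \emph{constellation} is a tuple $Z=(\xi_1,\eta_1,\dots,\xi_n,\eta_n)$
of commuting operators on $M$ such that $w\xi_iw^{-1}=\xi_{w(i)}$ and
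$w\eta_iw^{-1}=\eta_{w(i)}$ for all $w\in S_n$ and $i\in[n]$. Put
\[
F=F(Z)=\sum_i\bigl([\xi_i^*,\xi_i]+[\eta_i^*,\eta_i]\bigr),\qquad
K=2\sum_{i<j}s_{ij}.
\]
We call $Z$ \emph{balanced} if $F=K$.
\end{defn}

The word constellation is taken from \cite{CI04}. Both $F$ and $K$ are
self-adjoint, have trace zero, and commute with $S_n$. Let $\|Z\|^2$ be
the sum of the squared norms of the $2n$ entries of $Z$, and let $r(Z)$
be the largest of their spectral radii. The function $r$ is continuous.
We call $Z$ \emph{nilpotent} if $r(Z)=0$.

Any $f\in S$ can be evaluated at $Z$, and $wf(Z)w^{-1}=(wf)(Z)$. Hence
the functional
\begin{equation}\label{e:ell}
\ell_Z(f)=\ip{f(Z)v_+}{v_-}\qquad\text{satisfies}\qquad
\ell_Z(wf)=\epsilon(w)\ell_Z(f).
\end{equation}
We shall show that $\ell_Z(fg)$ has rank $n!$ when $Z$ is balanced and
nilpotent, and that each $\tau_I$ in Theorem~\ref{t:rank} is proportional
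to such an $\ell_Z$.

\subsection{An example}

Take $n=2$, $\eta_1=\eta_2=0$ and $\xi_2=-\xi_1$, where $\xi_1v_+=av_-$
and $\xi_1v_-=bv_+$. If $ab=t^2\ne0$, the joint eigenvalues of $Z$ are
the two orderings of the points $(\pm t,0)$. The obvious choice $a=b=t$
tends to $Z=0$ as $t\to0$. But $F=2(|a|^2-|b|^2)s_{12}$, so $Z$ is
balanced exactly when $|a|^2-|b|^2=1$. Under this condition $b\to0$ and
$|a|\to1$, and the limiting module is $\CC[x_1]/(x_1^2)$.

\subsection{A trace inequality}\label{ss:ineq}

For a constellation $Z$ and $i,j\in[n]$, define
\[
F_{ij}=[\xi_i^*,\xi_j]+[\eta_j^*,\eta_i],\qquad
K_{ij}=\begin{cases}-s_{ij}&\text{if }i\ne j,\\[2pt]
\sum_{k\ne i}s_{ik}&\text{if }i=j.\end{cases}
\]
Note the reversed indices in the second term of $F_{ij}$. We have
$F=\sum_iF_{ii}$ and $K=\sum_iK_{ii}$. For $T\subseteq[n]$, put
$\xi_T=\sum_{i\in T}\xi_i$, $\eta_T=\sum_{i\in T}\eta_i$, and
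\[
F_T=\sum_{i,j\in T}F_{ij}=[\xi_T^*,\xi_T]+[\eta_T^*,\eta_T],\qquad
K_T=\sum_{i,j\in T}K_{ij}=\sum_{i\in T,\ j\notin T}s_{ij}.
\]

If $a,b,c,d$ are operators on $M$ and $[b,c]=0$, then
\begin{equation}\label{e:swap}
\ip{[a^*,b]}{[c^*,d]}=\ip{[a^*,c]}{[b^*,d]}.
\end{equation}
Indeed, the left side is $\tr([a^*,b][d^*,c])=-\tr(a^*[b,[c,d^*]])$, and
$\ad b$ commutes with $\ad c$. In particular,
$\|[a^*,b]\|^2=\ip{[a^*,a]}{[b^*,b]}$ when $a$ and $b$ commute. Summing
this over all ordered pairs of entries of $Z$ gives
\begin{equation}\label{e:normF}
\|F\|^2=\sum_{i,j}\Bigl(\|[\xi_i^*,\xi_j]\|^2+\|[\eta_i^*,\eta_j]\|^2
+2\|[\xi_i^*,\eta_j]\|^2\Bigr).
\end{equation}

\begin{prop}\label{p:ineq}
Every constellation satisfies
\[
\sum_{i,j}\|F_{ij}-K_{ij}\|^2\le\|F-K\|^2 .
\]
In particular, if $Z$ is balanced, then $F_{ij}=K_{ij}$ for all $i,j$,
and so $F_T=K_T$ for all $T\subseteq[n]$.
\end{prop}

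\begin{proof}
Expanding the squares, we see that it suffices to prove
\[
\sum_{i,j}\|F_{ij}\|^2\le\|F\|^2,\qquad
\sum_{i,j}\ip{F_{ij}}{K_{ij}}=\ip FK,\qquad
\sum_{i,j}\|K_{ij}\|^2=\|K\|^2 .
\]

By \eqref{e:swap}, the cross term in $\|F_{ij}\|^2$ is
\begin{align*}
2\re\ip{[\xi_i^*,\xi_j]}{[\eta_j^*,\eta_i]}
&=2\re\ip{[\xi_i^*,\eta_j]}{[\xi_j^*,\eta_i]}\\
&\le\|[\xi_i^*,\eta_j]\|^2+\|[\xi_j^*,\eta_i]\|^2 .
\end{align*}
Summing over $i,j$ and comparing with \eqref{e:normF} gives the first
relation.

If $s_{ij}$ preserves $T$, it commutes with $\xi_T$ and $\eta_T$, and so
$\tr(F_Ts_{ij})=0$. This applies to $T=\{i,j\}$, and to $T=\{k\}$ for
$k\ne i,j$. Since
\[
F_{ii}+F_{jj}-F_{ij}-F_{ji}=2F-F_{\{i,j\}}-2\sum_{k\ne i,j}F_{\{k\}},
\]
we obtain the second relation:
\begin{align*}
\sum_{i,j}\ip{F_{ij}}{K_{ij}}
&=\sum_{i<j}\tr\bigl((F_{ii}+F_{jj}-F_{ij}-F_{ji})s_{ij}\bigr)\\
&=\sum_{i<j}2\tr(Fs_{ij})=\ip FK .
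\end{align*}

Distinct transpositions are orthogonal, so both sides of the third
relation equal $2n(n-1)\,n!$.
\end{proof}

\subsection{Nilpotent constellations}\label{ss:nilp}

Here we follow \cite[Lemma 3.1]{Gri26}, with the next lemma in place of a
calculation with contents of partitions.

\begin{lem}\label{l:sym}
Let $E$ be a nonzero unitary representation of $S_n$. If
$\ip{K_Tu}{u}\ge0$ for all $T\subseteq[n]$ and $u\in E$, then $E$
contains the trivial representation. If $\ip{K_Tu}{u}\le0$ for all $T$
and $u$, then $E$ contains the sign representation.
\end{lem}

\begin{proof}
Let $S_T\subseteq S_n$ be the group of permutations of $T$. Choose $T$
maximal such that $S_T$ fixes a nonzero vector $u\in E$. For
$j\notin T$, the identity and the $s_{ij}$ with $i\in T$ represent the
left cosets of $S_T$ in $S_{T\cup\{j\}}$. So $u+\sum_{i\in T}s_{ij}u$ is
fixed by $S_{T\cup\{j\}}$, and it vanishes by maximality. Summing over
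$j\notin T$ gives $K_Tu=-(n-|T|)u$. The first hypothesis therefore forces
$T=[n]$. For the second assertion, apply the first to
$E\otimes\epsilon$.
\end{proof}

\begin{prop}\label{p:nilp}
If $Z$ is balanced and nilpotent, then the bilinear form
$(f,g)\mapsto\ell_Z(fg)$ on $S$ has rank $n!$.
\end{prop}

\begin{proof}
We have $\ell_Z(fg)=\ip{g(Z)v_+}{f(Z)^*v_-}$. So it suffices to show that
the $S_n$-stable subspaces
\[
N_+=\{g(Z)v_+:g\in S\},\qquad N_-=\{f(Z)^*v_-:f\in S\}
\]
are both equal to $M$.

Suppose $N_+^\perp\ne0$. The commuting nilpotent operators
$\xi_i^*,\eta_i^*$ preserve $N_+^\perp$, so their common kernel $E$ in
$N_+^\perp$ is nonzero. It is $S_n$-stable. For $u\in E$,
Proposition~\ref{p:ineq} gives
\[
\ip{K_Tu}{u}=\ip{F_Tu}{u}=\|\xi_Tu\|^2+\|\eta_Tu\|^2\ge0 .
\]
By Lemma~\ref{l:sym}, $v_+\in E\subseteq N_+^\perp$. This contradicts
$v_+\in N_+$.

Likewise, if $N_-^\perp\ne0$, the common kernel of the $\xi_i,\eta_i$ in
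$N_-^\perp$ is nonzero and $S_n$-stable. On it we have
$\ip{K_Tu}{u}=-\|\xi_T^*u\|^2-\|\eta_T^*u\|^2\le0$. So it contains $v_-$,
which contradicts $v_-\in N_-$.
\end{proof}

\subsection{Balancing a free orbit}\label{ss:exist}

\begin{lem}\label{l:bound}
There is a constant $C$, depending only on $n$, such that every
constellation satisfies $\|Z\|^2\le C\bigl(r(Z)^2+\|F(Z)\|\bigr)$.
\end{lem}

\begin{proof}
The constellations form a closed cone, on which $r(Z)^2+\|F(Z)\|$ is
continuous and homogeneous of degree two. By compactness of the unit
sphere, it suffices to show that this function vanishes only at $Z=0$. If
it vanishes, each entry of $Z$ is nilpotent, and is normal by
\eqref{e:normF}. A normal nilpotent operator is zero.
\end{proof}

For a free $S_n$-orbit $\Omega\subseteq(\CC^2)^n$, let $\Ccal(\Omega)$ be
the set of constellations $Z$ such that $f(Z)=0$ for every $f\in S$
vanishing on $\Omega$.

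\begin{prop}\label{p:exist}
The set $\Ccal(\Omega)$ contains a balanced constellation.
\end{prop}

\begin{proof}
The set is closed. It is nonempty, because $\CC[\Omega]\cong M$ as
representations and the coordinates act on $\CC[\Omega]$ by
multiplication. Any $Z\in\Ccal(\Omega)$ makes $M$ a $\CC[\Omega]$-module,
so $M$ is the direct sum of joint eigenspaces $M_p$ for $p\in\Omega$.
Since $wM_p=M_{wp}$ and $\dim M=|\Omega|$, each $M_p$ is a line, and an
operator commuting with both $Z$ and $S_n$ is a scalar.

The function $r$ is constant on $\Ccal(\Omega)$. By Lemma~\ref{l:bound},
$\|F(Z)-K\|^2$ has compact sublevel sets on $\Ccal(\Omega)$, so it
attains its minimum at some $Z$. Put $h=F(Z)-K$. This operator is
self-adjoint and commutes with $S_n$, so the curve $Z(t)=e^{th}Ze^{-th}$,
for real $t$, lies in $\Ccal(\Omega)$. Each entry $\zeta$ of $Z$ has
derivative $\dot\zeta=[h,\zeta]$ at $t=0$. Hence
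\[
0=\frac{d}{dt}\Big|_{t=0}\|F(Z(t))-K\|^2
=4\re\sum_\zeta\tr\bigl(h[\dot\zeta^*,\zeta]\bigr)
=-4\sum_\zeta\|[h,\zeta]\|^2 .
\]
So $h$ commutes with $Z$ and is a scalar. Its trace is zero, so $h=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:rank}}\label{ss:proof}

Let $V(I)$ be supported at the origin. Since $H_n$ is irreducible, there
is a sequence $I_k\in H_n^\circ$ converging to $I$ in the classical
topology. Trivialize $\Ocal(1)$ near $I$, so that
$\tau_{I_k}(f)\to\tau_I(f)$ for each $f\in S$.

By Proposition~\ref{p:exist}, we can choose balanced constellations
$Z_k\in\Ccal(\Omega_{I_k})$. The points of $V(I_k)$ tend to the origin,
so $r(Z_k)\to0$. Since $F(Z_k)=K$, Lemma~\ref{l:bound} shows that the
$Z_k$ are bounded. After passing to a subsequence, they converge to a
constellation $Z$, which is balanced and nilpotent.

By \eqref{e:ell} and Lemma~\ref{l:generic}(2), we have
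$\ell_{Z_k}=c_k\tau_{I_k}$ for some scalars $c_k$. Evaluating at one
polynomial on which $\tau_I$ is nonzero shows that the $c_k$ converge,
say to $c$. Then $\ell_Z=c\,\tau_I$. By Proposition~\ref{p:nilp}, the
form $c\,\beta_I$ has rank $n!$. Hence $c\ne0$, and $\beta_I$ has rank
$n!$. \qed

\medskip
This also completes the proof of Theorem~\ref{t:main}.

\section{Applications and remarks}\label{s:appl}

\subsection{The $n!$ theorem}

Let $\mu$ be a partition of $n$, and let $(p_1,q_1),\dots,(p_n,q_n)$ be
the cells of its diagram, with rows and columns numbered from zero. Put
$\Delta_\mu=\det(x_i^{p_j}y_i^{q_j})$. Let $D_\mu$ be the span of
$\Delta_\mu$ and its partial derivatives of all orders.

\begin{cor}[Haiman]
We have $\dim D_\mu=n!$.
\end{cor}

\begin{proof}
Let $I\in H_n$ be the ideal spanned by the monomials $x^py^q$ with
$(p,q)$ outside the diagram. Use the wedge product of the
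$x^{p_j}y^{q_j}$ as a basis of $\wedge^n(R/I)$. Then $\tau_I$ sends each
monomial of $S$ to its coefficient in $\Delta_\mu$. Therefore
\[
\bigl(f(\partial)\Delta_\mu\bigr)(0)=\tau_I(f)\prod_jp_j!\,q_j!
\qquad\text{for all }f\in S.
\]
A polynomial is zero exactly when all its derivatives vanish at the
origin. So $\ker\beta_I$ is the kernel of the surjection $S\to D_\mu$,
$f\mapsto f(\partial)\Delta_\mu$. Now apply Theorem~\ref{t:rank}.
\end{proof}

\subsection{Scope of the method}

Haiman deduces Macdonald positivity, and the identification of $H_n$ with
the Hilbert scheme of $S_n$-orbits, from the Cohen-Macaulay property of
$X_n$; see \cite{Hai99} and \cite[\S\S3.9, 5.1]{Hai01}. Those deductions
are unchanged. The polygraph theorem is bypassed here, not reproved, and
we make no claim about its other consequences, such as the arithmetic
normality of $X_n$.

With three sets of variables the analogue of Theorem~\ref{t:rank} fails
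for $n=4$ \cite[\S5.2]{Hai01}. The arguments of \S\ref{ss:exist} work for
any number of sets. The step of Section~\ref{s:const} that fails in this
example is Proposition~\ref{p:ineq}, whose proof pairs
$[\xi_i^*,\xi_j]$ with $[\eta_j^*,\eta_i]$ and leaves no room for a third
set.

\end{document}
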